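\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{parag}[equation]{}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\dn}{{\downarrow}}

\begin{document}

\title{Decidability of uninorm logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the decision problem for residuated lattices which are subdirect products of chains. In the representation theory of mv-algebras, an algebra is a family of chains over a compact spectrum and finitely presented algebras are described by finitely many linear pieces. We show that every finitely generated totally ordered commutative monoid, cancellative or not, has such a description. \emph{We deduce that the universal theory of commutative residuated chains is decidable, and that uninorm logic and involutive uninorm logic are decidable.} Commutativity is essential: the equational theories of residuated chains and of totally ordered groups are undecidable, the latter already in two variables.
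\end{abstract}

\maketitle

{\sc preface}

The results concern logics, but all the arguments are algebraic, and no proof theory is needed. For residuated lattices we refer to the books \cite{GJKO} and \cite{MPT}, and for semialgebraic sets to \cite{BCR}. The classical theorems we rely on are stated in section \ref{background}, except for three which are needed only in section \ref{noncommutative} and are stated there.

\tableofcontents

{\sc introduction.}

Uninorm logic UL was introduced by Metcalfe and Montagna \cite{MM}, together with its involutive version IUL. It is the logic of bounded pointed commutative residuated chains and, by the main theorem of \cite{MM}, the logic of all residuated uninorms on $[0,1]$. \L ukasiewicz logic, G\"odel logic and the logic MTL of left continuous t-norms are among its extensions. Whether UL is decidable has been an open problem since its introduction (see \cite{BLR}, \cite{MPT}). We prove that \emph{UL and IUL are decidable, and so are their finite consequence relations} (theorem \ref{UL}).

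The closest positive results assume weakening or a form of contraction, and use well quasi-orders, either to build finite models \cite{BvA} or to bound a proof search \cite{BLR}. Neither rule holds in UL, and UL and IUL lack the finite model property \cite{W}. If the restriction to chains is dropped, finite consequence is undecidable \cite{LMSS}, \cite{BvA}.

Our argument has a parallel in the work of Dubuc and Poveda \cite{DP}. They view an mv-algebra as a family of chains over its spectrum, and they derive their representation theorem from two facts. The spectrum is compact, and in the finitely presented case everything is glued from finitely many linear pieces. Compactness and linear pieces appear here too. No polyhedral description of the free UL-algebras is available, so we ask for linear pieces one fiber at a time, and only for the monoid that the given elements generate in the fiber. This monoid is always finitely presented.

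Section \ref{background} collects the known facts that we use.

In section \ref{spectrum} we construct the spectrum of a free commutative monoid, whose fibers are the finitely generated totally ordered commutative monoids. Its compactness gives a finite certificate for every condition which holds in no fiber.

In section \ref{decision} we reduce the main theorem to two lemmas. The \emph{linearity lemma} (lemma \ref{linearity}) says that the order of every fiber is piecewise linear with real coefficients. The \emph{witness lemma} (lemma \ref{witness}) gives a finite certificate for every condition which holds in a piecewise linear fiber. Searching for both kinds of certificate, in the manner of McKinsey \cite{McK}, decides the $\forall\exists$ theory of totally ordered commutative monoids (theorem \ref{main}). In section \ref{uninorm} we apply this to residuated chains.

In section \ref{linearitys} we prove the linearity lemma. We first recall the cancellative case, which is the familiar description of term orders by real linear forms \cite{Ro}. For earlier work on the structure of the non cancellative monoids see \cite{EKMMW} and \cite{V}. In section \ref{witnesss} we prove the witness lemma.

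In section \ref{noncommutative} we remove commutativity. The equational theories of all lattice-ordered groups \cite{HM}, of all distributive lattice-ordered monoids \cite{CGMS} and of all residuated lattices \cite{GJKO} are decidable. The same questions for the totally ordered members of these classes were left open (see \cite{CM}, \cite{CGMS}, \cite{MPT}). We show that \emph{the three theories are undecidable} (theorem \ref{undecidable}). The source of undecidability is a group constructed by Bludov and Glass \cite{BG}. Our contribution is a way to express its defining relations by strict inequalities. A result of the same kind for well orders on terms is due to Zantema \cite{Z}.

Finally, an appendix proves the known facts on integer points of polyhedra which we need, in a form with parameters.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background, terminology and notation} \label{background}
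%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{parag} \label{om} {\bf Ordered monoids} \end{parag}
\begin{enumerate}
\item An \emph{ordered monoid} is a monoid with a \emph{total} order such that $x \leq y$ implies $xz \leq yz$ and $zx \leq zy$. Thus $xz < yz$ implies $x < y$. We do not assume cancellation, and the unit may lie anywhere in the order. Commutative monoids are written additively, except when they are residuated.

\item A congruence is \emph{convex} if its classes are convex. The quotient is then an ordered monoid, and the quotient map is monotone.

\item \label{holder} A finitely generated ordered abelian group has finitely many convex subgroups, and they form a chain. The subgroup generated by an initial segment of the non negative elements is convex. If the group is not zero, it has a monotone homomorphism to $\R$ whose kernel is its largest proper convex subgroup (H\"older's theorem).
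\end{enumerate}

\begin{parag} \label{rl} {\bf Residuated chains} \end{parag}
\begin{enumerate}
\item A \emph{residuated lattice} is a lattice with a monoid structure $(\cdot,\, e)$ and two operations $\backslash$, $/$ such that $xy \leq z \iff y \leq x \backslash z \iff x \leq z/y$. In the commutative case we write $x \to z$ for $x \backslash z$. A \emph{residuated chain} is a totally ordered residuated lattice. Subdirect products of residuated chains are called \emph{semilinear}.

\item A \emph{UL-chain} is a commutative residuated chain with a least element $\bot$, a greatest element $\top$, and an arbitrary constant $f$. It satisfies $\bot x = \bot$. We write $\neg x = x \to f$. An \emph{IUL-chain} is a UL-chain where $\neg\neg x = x$.

\item \label{completeness} A formula $\varphi$ follows from $\varphi_1, \ldots, \varphi_n$ in UL if and only if every UL-chain satisfies
$$
e \leq \varphi_1 \;\&\; \cdots \;\&\; e \leq \varphi_n \;\Rightarrow\; e \leq \varphi .
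$$
The same holds for IUL and IUL-chains \cite{MM}.

\item \label{regular} In a UL-chain the elements of the form $\neg x$ are called \emph{regular}. They form an IUL-chain with product $\neg\neg(xy)$, unit $\neg\neg e$, and the same order, residual and constant $f$. This is the image of the nucleus $\neg\neg$ (see \cite{GJKO}, chapter 3).
\end{enumerate}

\begin{parag} \label{pa} {\bf Finitely generated commutative monoids} \end{parag}

A subset of $\Z^n$ is \emph{Presburger} if it is first order definable in $(\Z, +, \leq, 0, 1)$. A map is Presburger if its graph is.

\begin{enumerate}
\item \label{semilinear} Presburger sentences are decidable. From a formula for a Presburger set one can compute a decomposition of the set as a finite union of sets $A(\N^d)$, where $A$ is an affine map with integer coefficients \cite{GS}.

\item \label{redei} Every congruence of a finitely generated commutative monoid is finitely generated \cite{Re}. Thus its congruences satisfy the ascending chain condition. So do its ideals, by Dickson's lemma. We count the empty set as an ideal.

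\item \label{es} Every congruence of $\N^k$ is a Presburger subset of $\N^k \times \N^k$ \cite{ES}. It follows that for elements $b, b', g_i, g'_i$ of any finitely generated commutative monoid, the set
$$
\textstyle \{ m \in \N^n \;|\; b + \sum m_i g_i = b' + \sum m_i g'_i \}
$$
is Presburger.
\end{enumerate}

\begin{parag} \label{tarski} {\bf Real numbers} \end{parag}

A \emph{real formula} is a first order formula of ordered fields, without parameters. By Tarski's theorem it is effectively equivalent over $\R$ to a boolean combination of sign conditions on rational polynomials. A vector $\theta \in \R^r$ is \emph{independent} if its coordinates are linearly independent over $\Q$. Given a vector of real algebraic numbers, we can decide whether it satisfies a real formula and, by linear algebra in a number field, whether it is independent.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
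\section{The spectrum of a free commutative monoid} \label{spectrum}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{parag} {\bf Construction of $Z_k$.}
A point $P$ of $Z_k$ is a relation $\leq_P$ on $\N^k$ which is total and transitive, and satisfies
$$
x \leq_P y \;\Rightarrow\; x + z \leq_P y + z .
$$
The relation ``$x \leq_P y$ and $y \leq_P x$'' is a congruence $\equiv_P$. The quotient $M_P$ is an ordered monoid, which we call the \emph{fiber} at $P$. Up to isomorphism, the fibers are exactly the commutative ordered monoids with $k$ distinguished generators.

The sets $W_{x,y} = \{P \;|\; x \leq_P y\}$ correspond to the zero sets which form the base of the coZariski topology in \cite{DP}. Since we shall meet strict inequalities, we give $Z_k$ the topology generated by these sets and their complements. This is the topology induced by the product space $2^{\N^k \times \N^k}$.
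\end{parag}

\begin{parag} \label{conditions} {\bf Conditions.}
A \emph{condition} is a universal sentence $\psi$ in the language $+,\, 0,\, \leq$ with constants $a_1, \ldots, a_k$. We read the constants as the generators, and set
$$
Z(\psi) = \{P \in Z_k \;|\; M_P \text{ satisfies } \psi\}.
$$
Universal sentences pass to submonoids. Therefore $\psi$ has a model among commutative ordered monoids if and only if $Z(\psi) \neq \emptyset$.

Replace each equality in $\psi$ by two inequalities, and add the three axioms which define $Z_k$. We obtain a universal sentence $\psi^+$ about a binary relation on $\N^k$. The relations which satisfy $\psi^+$ are the points of $Z(\psi)$.
\end{parag}

\begin{lemma}[compactness lemma] \label{compactness}
The space $Z_k$ is compact, and the set of conditions $\psi$ such that $Z(\psi) = \emptyset$ is recursively enumerable.
\end{lemma}
\begin{proof}
An instance of $\psi^+$, obtained by substituting elements of $\N^k$ for the variables, involves finitely many pairs. So it defines a clopen subset of the compact space $2^{\N^k \times \N^k}$. In particular $Z_k$ is closed in this space. The set $Z(\psi)$ is the intersection of all the instances. It is empty if and only if finitely many of them have empty intersection, and this can be checked by a truth table.
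\end{proof}

\begin{definition}
A function $\delta: \N^k \times \N^k \to \R$ is \emph{piecewise linear} if $\delta(x,y) = \theta \cdot s(x,y)$ for a vector $\theta \in \R^r$ and a Presburger map $s: \N^k \times \N^k \to \Z^r$. A point $P$ is \emph{piecewise linear} if there is such a function with
$$
x \leq_P y \;\iff\; \delta(x,y) \geq 0 .
$$
In this case we say that $\delta$ \emph{represents} $P$.
\end{definition}

\begin{remark} \label{cases}
Piecewise linear functions can be glued along a finite partition into Presburger sets: concatenate the vectors $\theta$. Also, $\theta$ can always be taken independent: replace its coordinates by a basis of the subgroup of $\R$ which they generate together with $1$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The decision theorem} \label{decision}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

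The next two lemmas will be proved in sections \ref{linearitys} and \ref{witnesss}.

\begin{lemma}[linearity lemma] \label{linearity}
Every point of $Z_k$ is piecewise linear.
\end{lemma}

\begin{lemma}[witness lemma] \label{witness}
The set of conditions $\psi$ such that $Z(\psi)$ contains a piecewise linear point is recursively enumerable.
\end{lemma}

\begin{theorem}[Decision Theorem] \label{main}
There is an algorithm which decides whether an $\exists\forall$ sentence in the language $+,\, 0,\, \leq$ holds in some commutative ordered monoid. Equivalently, the $\forall\exists$ theory of commutative ordered monoids is decidable.
\end{theorem}
\begin{proof}
Read the existential variables as constants, so that the sentence becomes a condition $\psi$. By \ref{conditions} we have to decide whether $Z(\psi)$ is empty. The conditions for which it is empty are recursively enumerable by lemma \ref{compactness}. The others are recursively enumerable by lemmas \ref{linearity} and \ref{witness}.
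\end{proof}

The algorithm runs two searches side by side, and we obtain no explicit bound for its running time.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Residuated chains and uninorm logic} \label{uninorm}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

An equation $a = b \to c$ is a universal statement about the underlying ordered monoid. The standard completions (see \cite{GJKO}) supply all the other residuals.

\begin{proposition} \label{translation}
Let $\mathcal{K}$ be the class of commutative residuated chains, of UL-chains, or of IUL-chains. From an existential sentence $\chi$ in the language of $\mathcal{K}$ one can compute an $\exists\forall$ sentence $\chi^*$ such that $\chi$ holds in some member of $\mathcal{K}$ if and only if $\chi^*$ holds in some commutative ordered monoid.
\end{proposition}
\begin{proof}
Introduce an existential variable for each subterm of $\chi$ and for each constant of the language. Then the matrix of $\chi$ becomes a boolean combination of inequalities between variables, in conjunction with defining equations
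$$
a = e, \quad a = bc, \quad a = b \wedge c, \quad a = b \vee c, \quad a = b \to c .
$$
In a chain the first four are quantifier free statements about the ordered monoid. Replace the last one by
\begin{equation} \label{residual}
\forall x \; (xb \leq c \iff x \leq a).
\end{equation}
For UL and IUL add $\forall x \, (\bot \leq x \leq \top \;\&\; \bot x = \bot)$. For IUL add also, for each of the existential variables $a$, a new one $a'$, with the statements (\ref{residual}) which express $a' = a \to f$ and $a = a' \to f$. The result is $\chi^*$. Clearly a member of $\mathcal{K}$ which satisfies $\chi$ satisfies $\chi^*$.

Conversely, let $M$ satisfy $\chi^*$. Its down-sets form a commutative residuated chain $D$ under inclusion, with unit $\dn e$ and
$$
X \cdot Y = \dn \{xy \;|\; x \in X,\; y \in Y\}, \qquad X \to Y = \{z \;|\; zX \subset Y\}.
$$
The map $a \mapsto \dn a$ is an embedding of ordered monoids, and (\ref{residual}) says that $\dn a = \dn b \to \dn c$. This settles the first case.

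In the second case keep only the non empty down-sets, that is, those which contain $\bot$. They are closed under the product, and under $\to$ because $\bot X = \{\bot\}$. They form a UL-chain with constants $\dn\bot$, $\dn\top$, $\dn f$, and this chain satisfies $\chi$.

In the third case pass to its regular elements, \ref{rl} (\ref{regular}). For each of our variables, $\dn a = \neg \dn a'$ is regular. So the defining equations remain true, and $\dn\bot$, $\dn\top$ are still the bounds. We obtain an IUL-chain which satisfies $\chi$.
\end{proof}

\begin{theorem} \label{UL}
The universal theories of commutative residuated chains, of UL-chains and of IUL-chains are decidable. Provability and finite consequence are decidable in UL and in IUL.
\end{theorem}
\begin{proof}
Apply proposition \ref{translation} and theorem \ref{main} to the negation of a universal sentence. The second assertion follows by \ref{rl} (\ref{completeness}).
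\end{proof}

A quasi-equation holds in all subdirect products of a class of chains if and only if it holds in those chains. Thus:

\begin{corollary}
The equational and quasi-equational theories of semilinear commutative residuated lattices are decidable. In particular, a single algorithm solves the word problem for all the finitely presented algebras of this variety.
\qed\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The linearity lemma} \label{linearitys}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

{\sc The cancellative case.}

If $M_P$ is cancellative, it lies in a finitely generated ordered abelian group. Let $0 = H_0 \subset \cdots \subset H_n$ be the convex subgroups, and let $\rho_i : H_i \to \R$ be monotone with kernel $H_{i-1}$. Then $P$ is represented by the function which equals $\rho_i(y - x)$ when $y - x \in H_i \setminus H_{i-1}$, and equals $0$ when $x \equiv_P y$.

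The order is thus built in layers. The first layer compares the elements within each coset of $H_1$, and the others come from the quotient by $H_1$. In general there is no ambient group. We shall find a first layer by inverting suitable elements.

\vspace{1ex}

{\sc The first layer in the general case.}

Until the end of \ref{E}, $M$ is a finitely generated commutative ordered monoid with more than one element.

\begin{parag} \label{L} {\bf Construction of $L$.}
For $x \neq y$ in $M$ consider the ideal
$$
\Ann(x,y) = \{r \in M \;|\; r + x = r + y\}.
$$
As one does to find an associated prime of a module, choose $p < q$ such that $\pp = \Ann(p,q)$ is maximal among these ideals, \ref{pa} (\ref{redei}). Let $F = M \setminus \pp$. Then $0 \in F$. If $u \in F$, then $u + p \neq u + q$, and $\Ann(u+p,\, u+q)$ contains $\pp$, so it equals $\pp$. Hence $u + v \in F$ for all $v \in F$. Thus $F$ is a submonoid. Since $\pp$ is an ideal, a sum of generators of $M$ lies in $F$ exactly when each summand does.

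Let $L$ be the monoid of formal differences $x - u$, with $x \in M$ and $u \in F$, where
$$
x - u \leq y - v \;\iff\; x + v + w \leq y + u + w \;\text{ for some } w \in F,
$$
and two differences are identified when each is below the other. It is a finitely generated commutative ordered monoid. The canonical homomorphism $\lambda: M \to L$ is monotone, and $\lambda x = \lambda y$ if and only if $x + w = y + w$ for some $w \in F$.

The differences of elements of $F$ form a finitely generated ordered group $G \subset L$, which acts on $L$ by order automorphisms. Every element of $L$ belongs to $G$ or to $G + \lambda(\pp)$.
\end{parag}

\begin{parag} \label{K} {\bf Thin intervals.}
An interval $I = [x,y]$ of $L$ is \emph{thin} if $x < y$ and $\lambda r + x = \lambda r + y$ for all $r \in \pp$. Addition of $\lambda r$ is then constant on $I$. The interval $[\lambda p, \lambda q]$ is thin, and the translates of a thin interval by $G$ are thin.

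For $g \in G$, the interval $g + I$ meets $I$ if and only if $|g| + x \leq y$. Let $H(I)$ be the subgroup generated by these elements $g$. It is convex, by \ref{om} (\ref{holder}). Let $H$ be the smallest of the subgroups $H(I)$, as $I$ ranges over the thin intervals.

Take any thin $I$ with $H(I) = H$, and set $K = H + I$. The following hold.

\begin{enumerate}
\item \label{K1} $K$ is convex, and for each $r \in \pp$ addition of $\lambda r$ is constant on $K$. Indeed, each interval $h + I$, $h \in H$, is joined to $I$ by a finite sequence of such intervals in which consecutive ones meet.

\item \label{K2} If $g \in G$ and $g + K$ meets $K$, then $g \in H$, and so $g + K = K$. Indeed, $g + h + I$ meets $I$ for some $h \in H$.

\item \label{K3} If $x < y$ are in $K$, then $[x,y]$ is thin and $H([x,y]) = H$. Indeed, it is thin by (\ref{K1}). We have $H([x,y]) \subset H$ by (\ref{K2}), and $H$ is the smallest.
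\end{enumerate}

By (\ref{K2}), the sets $g + K$, $g \in G$, together with the remaining singletons, form a partition of $L$. Denote its equivalence relation by $\sim$. Addition of an element of $G$ permutes the classes, and addition of an element of $G + \lambda(\pp)$ sends each class to a point. Thus $\sim$ is a convex congruence.
\end{parag}

\begin{proposition} \label{orbits}
$K$ is a finite union of orbits $H + z_1, \, \ldots, \, H + z_n$.
\end{proposition}
\begin{proof}
By \ref{pa} (\ref{redei}) the congruence $\sim$ is generated by finitely many pairs $(x_i, y_i)$. A point $x \in K$ is congruent to some other point. So $x$ is one of the two members of a pair $(z + x_i,\, z + y_i)$ with $z + x_i \neq z + y_i$. Such a $z$ is not in $G + \lambda(\pp)$, hence it is in $G$. Therefore $K$ meets only finitely many orbits of $G$. By \ref{K} (\ref{K2}), two points of $K$ in the same orbit of $G$ are in the same orbit of $H$.
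\end{proof}

\begin{proposition} \label{coordinate}
The interval $I$ can be chosen so that there are a homomorphism $\rho : H \to \R$ and a strictly increasing function $\tau : K \to \R$ with
$$
\tau(h + x) = \rho(h) + \tau(x), \qquad h \in H,\; x \in K .
$$
\end{proposition}
\begin{proof}
Start with any thin $I$ such that $H(I) = H$. If $H$ fixes every point of $K$, then $K$ is finite by proposition \ref{orbits}. Take $\rho = 0$ and any strictly increasing $\tau$.

Otherwise there are $x_0 \in K$ and $h_0 > 0$ in $H$ with $x_0 < h_0 + x_0$. By \ref{K} (\ref{K3}) we can replace $I$ by $[x_0,\, h_0 + x_0]$, and $K$ by the new set $H + I$. Let $\rho : H \to \R$ be a non zero monotone homomorphism, and define
$$
\tau(x) = \sup \, \{\rho(h) \;|\; h \in H,\;\; h + x_0 \leq x\}.
$$
Let $x \in I$. Then $h = 0$ occurs in this set. Since $2h_0 + x_0 > h_0 + x_0 \geq x$, every $h$ which occurs is smaller than $2h_0$. So $\tau(x)$ is finite. The equation $\tau(h + x) = \rho(h) + \tau(x)$ follows from the definition, and shows that $\tau$ is finite on all of $K$. Clearly $\tau$ is monotone.

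Suppose that $x < y$ in $K$ and $\tau(x) = \tau(y)$. By \ref{K} (\ref{K3}), $H$ is generated by the elements $g \geq 0$ with $g + x \leq y$. For each of them, $\tau(x) \leq \rho(g) + \tau(x) \leq \tau(y)$, so $\rho(g) = 0$. Then $\rho = 0$, a contradiction.
\end{proof}

We fix $I$, $\rho$ and $\tau$ as in this proposition, and return from $L$ to $M$.

\begin{proposition} \label{E}
Define a relation $E$ on $M$ by
$$
x \, E \, y \;\iff\; \lambda x \sim \lambda y \;\text{ and }\; r + x = r + y \;\text{ for all } r \in \pp .
$$
Then $E$ is a convex congruence, different from equality. If $x \, E \, y$ and $x \neq y$, there are $g \in G$, $h \in H$ and indices $i, j$ such that
\begin{equation} \label{position}
\lambda x = g + z_i, \qquad \lambda y = g + h + z_j .
\end{equation}
For any such choice,
\begin{equation} \label{comparison}
x \leq y \;\iff\; \rho(h) + \tau(z_j) - \tau(z_i) \geq 0 .
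\end{equation}
\end{proposition}
\begin{proof}
The relation $E$ is an intersection of convex congruences. To see that it is not equality, translate $I$ by an element of $\lambda(F)$ so that its end points have the form $\lambda x < \lambda y$. For each generator $r$ of $M$ which lies in $\pp$ there is $w_r \in F$ with $r + x + w_r = r + y + w_r$. Let $w$ be the sum of these elements $w_r$. Every element of $\pp$ has one of these generators as a summand. So $x + w$ and $y + w$ are related by $E$, and they are distinct.

Now let $x \, E \, y$ and $x \neq y$. Then $\Ann(x,y)$ contains $\pp$, so it equals $\pp$ by maximality. Hence $\lambda x \neq \lambda y$, and $x \leq y$ if and only if $\lambda x \leq \lambda y$. Since $\lambda x \sim \lambda y$, both points lie in one translate of $K$, and proposition \ref{orbits} gives (\ref{position}). Finally, $\lambda x \leq \lambda y$ is equivalent to $z_i \leq h + z_j$, and we apply $\tau$.
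\end{proof}

\vspace{1ex}

{\sc Gluing the layers.}

\begin{proof}[Proof of lemma \ref{linearity}]
Suppose that some point is not piecewise linear. By \ref{pa} (\ref{redei}) we can choose such a point $P$ with $\equiv_P$ maximal. The fiber $M = M_P$ has more than one element, since otherwise $\delta = 0$ represents $P$. Let $E$ be given by proposition \ref{E}. The quotient $M/E$ is the fiber at a point whose congruence is strictly larger than $\equiv_P$. So that point is represented by a piecewise linear function $\delta'$.

We use the same letter for an element of $\N^k$ and for its class in $M$. By \ref{pa} (\ref{es}) the following three cases are a partition of $\N^k \times \N^k$ into Presburger sets.

\vspace{1ex}

a) $x \equiv_P y$. Set $\delta(x,y) = 0$.

b) $x$ and $y$ are not related by $E$. Then they compare in $M$ as they do in $M/E$. Set $\delta(x,y) = \delta'(x,y)$.

c) $x \, E \, y$ and $x \not\equiv_P y$. Choose finite families $(g_l)$ and $(h_l)$ which generate $G$ and $H$ as monoids, and write $g = \sum m_l g_l$, $h = \sum n_l h_l$ with coefficients in $\N$. By \ref{pa} (\ref{es}), applied to $L$, the equations (\ref{position}) define a Presburger relation between $(x,y)$ and the tuple $(i, j, (m_l), (n_l))$. The lexicographically least tuple related to $(x,y)$ is a Presburger function of $(x,y)$. With this tuple set
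$$
\textstyle \delta(x,y) = \sum n_l \, \rho(h_l) + \tau(z_j) - \tau(z_i).
$$
This is a combination of the fixed real numbers $\rho(h_l)$, $\tau(z_1), \ldots, \tau(z_n)$, whose integer coefficients are Presburger functions of $(x,y)$.

\vspace{1ex}

By remark \ref{cases} the function $\delta$ is piecewise linear, and by (\ref{comparison}) it represents $P$. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The witness lemma} \label{witnesss}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A piecewise linear point involves arbitrary real numbers, and a condition has infinitely many instances. We first replace the instances by a single real formula, and then the real numbers by algebraic ones.

\begin{proposition} \label{formulas}
Given a condition $\psi$ and a formula defining a Presburger map $s : \N^k \times \N^k \to \Z^r$, one can enumerate real formulas $\varphi_1, \varphi_2, \ldots$ with the following property. For every independent $\theta \in \R^r$, the relation $\theta \cdot s(x,y) \geq 0$ is a point of $Z(\psi)$ if and only if $\theta$ satisfies some $\varphi_n$.
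\end{proposition}
\begin{proof}
Write $\psi^+$ with all its quantifiers in front, and let $t_i \leq t'_i$, $1 \leq i \leq m$, be its atomic formulas. The vectors $s_i = s(t_i, t'_i)$ are Presburger functions of the quantified variables. The truth of an instance depends only on the signs $\varepsilon_i \in \{-1, 0, 1\}$ of the numbers $\theta \cdot s_i$. List the patterns $\varepsilon$ which make it false. The relation satisfies $\psi^+$ if and only if none of them occurs.

Fix one of these patterns. Since $\theta$ is independent, $\theta \cdot s_i = 0$ means $s_i = 0$. Let the variables range over the values for which $s_i = 0$ whenever $\varepsilon_i = 0$. The resulting tuples $(s_1, \ldots, s_m)$ form a Presburger set, which does not depend on $\theta$. By \ref{pa} (\ref{semilinear}) we write it as a finite union of sets $A(\N^d)$, where $A = (A_1, \ldots, A_m)$ is affine. Then the pattern occurs if and only if one of the open polyhedra
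$$
\{ z \in \R^d \;|\; z_1, \ldots, z_d > -\tfrac{1}{2}, \;\;\; \varepsilon_i \, \theta \cdot A_i(z) > 0 \;\text{ whenever } \varepsilon_i \neq 0 \}
$$
contains an integer point.

We have computed finitely many families of open polyhedra, and we have to say that none of them has an integer point. Proposition \ref{latticefree} gives a sequence of real formulas for each family. Enumerate the conjunctions of one formula from each sequence.
\end{proof}

\begin{proposition} \label{algebraic}
A real formula $\varphi$ which is satisfied by an independent vector is satisfied by an independent vector of real algebraic numbers.
\end{proposition}
\begin{proof}
Let $\theta \in \R^r$ be independent and satisfy $\varphi$, and let $t = (t_1, \ldots, t_n)$ be a transcendence basis of $\Q(\theta)$. We can assume $n \geq 1$. Each $\theta_i$ is a simple root of its minimal polynomial over $\Q(t)$. By the implicit function theorem there are an open box $B \ni t$ with rational vertices and an analytic map $\Theta : B \to \R^r$, defined by a real formula, with $\Theta(t) = \theta$.

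The set of $t' \in B$ such that $\Theta(t')$ satisfies $\varphi$ is described by signs of rational polynomials. No non zero rational polynomial vanishes at $t$, so this set is a neighborhood of $t$. Shrinking $B$, we assume that it is all of $B$.

The set $\{(c, t') \in \R^r \times B \;|\; c \cdot \Theta(t') = 0\}$ is also described by the signs of finitely many rational polynomials $p_j(c, t')$. Let $D \geq 1$ bound their degrees. Let $\xi$ be the positive root of $X^{(D+1)^n} - 2$, an irreducible polynomial. Choose rationals $q_i$ such that the point $t'$ with coordinates
$$
t'_i = q_i + \xi^{(D+1)^{i-1}}
$$
lies in $B$. The monomials of degree at most $D$ in the numbers $t'_i - q_i$ are distinct powers of $\xi$, with exponents smaller than $(D+1)^n$. So no non zero rational polynomial of degree at most $D$ vanishes at $t'$.

The vector $\Theta(t')$ is algebraic and satisfies $\varphi$. Suppose $c \cdot \Theta(t') = 0$ with $c \in \Q^r$. Each polynomial $p_j(c, -)$ is either zero or different from zero at $t'$, so its sign is constant near $t'$. Hence $c \cdot \Theta$ vanishes near $t'$. Being analytic, it vanishes on $B$. Then $c \cdot \theta = 0$, and $c = 0$.
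\end{proof}

\begin{proof}[Proof of lemma \ref{witness}]
Given $\psi$, search for a formula defining a Presburger map $s$, one of the formulas $\varphi_n$ which proposition \ref{formulas} attaches to $\psi$ and $s$, and an independent algebraic vector which satisfies $\varphi_n$. Each candidate can be checked, by \ref{pa} (\ref{semilinear}) and \ref{tarski}. If the search succeeds, $Z(\psi)$ has a piecewise linear point. Conversely, if it has one, the search succeeds by remark \ref{cases} and propositions \ref{formulas} and \ref{algebraic}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Chains without commutativity} \label{noncommutative}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section monoids are written multiplicatively, with unit $1$. Orders on groups are total and invariant on both sides. We use the following theorems.

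\begin{parag} \label{ncfacts} {\bf Ordered groups} \end{parag}
\begin{enumerate}
\item \label{bg} There is a finitely presented group $G$ which admits an order and has unsolvable word problem \cite{BG}.

\item \label{neumann} Every countable ordered group embeds, with its order, in an ordered group with two generators \cite{N}.

\item \label{dvu} The totally ordered pseudo mv-algebras are, up to isomorphism, the intervals $[1, u]$ of ordered groups with a strong unit $u$. On such an interval $x \oplus y = xy \wedge u$ and $x \ominus y = xy^{-1} \vee 1$ are term operations \cite{D}.
\end{enumerate}

\vspace{1ex}

The failure of an equation in a chain can only express strict inequalities, so we have to turn the relations of $G$ into strict inequalities. There is an analogy with the description of the principal quotients $A/(c)$ of an mv-algebra, which are the sections over the basic open sets in \cite{DP}. There, two elements are identified when their distance is bounded by a multiple of $c$. We add a variable $c$ for which this still defines a congruence. A second variable $t$ will keep two given words apart.

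\begin{parag} \label{S} {\bf Construction of the system $S(w)$.}
Fix $G$ as in \ref{ncfacts} (\ref{bg}), with an order. Present it as a monoid by a finite alphabet $Y$, formed by generators and their formal inverses, and finitely many relations $r = 1$. For a word $w$ over $Y$, let $\overline{w}$ be its formal inverse. The system $S(w)$ has the variables $Y \cup \{c, t\}$ and consists of the following inequalities.
\begin{enumerate}
\item \label{S1} $c < 1$, and $c^2 y < y c$ for each $y \in Y$.
\item \label{S2} $c < r$ and $cr < 1$, for each relation $r = 1$.
\item \label{S3} $tc < c^2 t$, \quad $tw < wt$, \quad $\overline{w} t < t \overline{w}$, \quad $\overline{w} < cw$.
\end{enumerate}
\end{parag}

\begin{proposition} \label{sound}
If $S(w)$ has a solution in some ordered monoid, then $w \neq 1$ in $G$.
\end{proposition}
\begin{proof}
Evaluate words at the solution. For words $u, v$ over $Y$ write $u \approx v$ if $c^n u \leq v$ and $c^n v \leq u$ for some $n \geq 0$. This is an equivalence relation, preserved by multiplication on the right. It is preserved by multiplication on the left, since by (\ref{S1}) the inequality $c^n u \leq v$ gives $c^{2n} y u \leq y c^n u \leq y v$. By (\ref{S2}), $r \approx 1$ for each relation. So words which are equal in $G$ are equivalent. If $w = 1$ in $G$, then $w \approx \overline{w}$. As $c < 1$, it follows that $c^n w \leq \overline{w}$ for all large $n$.

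On the other hand, suppose $\overline{w} < c^n w$. Then (\ref{S3}) gives
$$
\overline{w}\, t \;<\; t\, \overline{w} \;\leq\; t\, c^n w \;\leq\; c^{2n}\, t\, w \;\leq\; c^{2n} w\, t ,
$$
and so $\overline{w} < c^{2n} w$. Since $\overline{w} < cw$, we have $\overline{w} < c^n w$ whenever $n$ is a power of $2$. Hence $w \neq 1$ in $G$.
\end{proof}

\begin{proposition} \label{complete}
There is a countable ordered group $\Gamma$, with fixed values for the variables $Y \cup \{c,t\}$, which solve $S(w)$ for every word $w$ such that $w > 1$ in $G$.
\end{proposition}
\begin{proof}
Let $B$ be the direct sum of copies $G_i$ of $G$, $i \in \Z$. An element of $B$ is positive if its first non trivial coordinate is positive. Order $B \times \Q$ lexicographically, with $B$ first. The automorphism which shifts each $G_i$ to $G_{i+1}$ and multiplies $\Q$ by $3$ preserves this order. Let $\Gamma = (B \times \Q) \rtimes \langle t \rangle$, where $x \mapsto txt^{-1}$ is this automorphism. Order $\Gamma$ first by the exponent of $t$, and then by $B \times \Q$.

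Evaluate $Y$ in $G_0$, and let $c$ be the element $-1$ of $\Q$. Then $c < 1$, $c$ commutes with $Y$, and each $r$ has value $1$. This gives (\ref{S1}) and (\ref{S2}). Next, $tct^{-1} = c^3 < c^2$. If $w > 1$, then $twt^{-1} < w$, because $twt^{-1} \in G_1$. Taking inverses, $\overline{w} < t\overline{w}t^{-1}$. Finally $\overline{w} < cw$, because $B$ is compared first.
\end{proof}

\begin{theorem} \label{undecidable}
Let $\mathcal{K}$ be any class of ordered monoids, one of which contains $\Gamma$ as an ordered submonoid. Then the set of equations in $\cdot,\, 1,\, \wedge,\, \vee$ which hold in $\mathcal{K}$ is not recursive. In particular, the equational theories of ordered groups, of ordered monoids, of semilinear residuated lattices and of semilinear cancellative residuated lattices are undecidable.
\end{theorem}
\begin{proof}
Write $S(w)$ as $u_i < v_i$, $1 \leq i \leq m$. As in the elimination of inverses in \cite{CGMS}, take new variables $z_i$, and consider the equation
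$$
\varepsilon(w): \qquad v_1 z_1 \wedge \cdots \wedge v_m z_m \;\leq\; u_1 z_1 \vee \cdots \vee u_m z_m .
$$
If it fails in an ordered monoid, then $u_i z_i < v_i z_i$, and so $u_i < v_i$, for all $i$. By proposition \ref{sound}, $w \neq 1$ in $G$. If $w > 1$ in $G$, it fails in $\Gamma$ at the values of proposition \ref{complete}, with $z_i = v_i^{-1}$. Therefore $w = 1$ in $G$ if and only if both $\varepsilon(w)$ and $\varepsilon(\overline{w})$ hold in $\mathcal{K}$.

For the last assertion, notice that $\Gamma$ is a cancellative residuated chain, with $x \backslash y = x^{-1}y$ and $y/x = yx^{-1}$.
\end{proof}

Subdirect products of ordered groups are known as \emph{representable} lattice-ordered groups. The free one on one generator is $\Z \times \Z$, so the number of generators in the next statement is the least possible.

\begin{corollary} \label{two}
The free representable lattice-ordered group on two generators has unsolvable word problem. It is undecidable whether a finite subset of the free group $F(a,b)$ is positive for some order of $F(a,b)$.
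\end{corollary}
\begin{proof}
By \ref{ncfacts} (\ref{neumann}), embed $\Gamma$ in an ordered group $\Gamma'$ generated by two elements $a, b \geq 1$. Fix words in $a, b$ for the values of the variables $Y \cup \{c,t\}$. Substitute them in the elements $u_i^{-1} v_i$, to obtain a finite set $T(w) \subset F(a,b)$. If $w > 1$ in $G$, all the elements of $T(w)$ are positive in $\Gamma'$. If $w = 1$, no homomorphism to an ordered group makes them all positive. Considering $w$ and $\overline{w}$, we see that it is undecidable whether a finite set $T \subset F(a,b)$ is made positive by some homomorphism $\pi$ to an ordered group.

Such a $\pi$ exists if and only if $\bigwedge T \leq 1$ fails in the free representable lattice-ordered group on $a, b$. As observed in \cite{CM}, it also exists if and only if $T$ is positive for an order of $F(a,b)$. Indeed, given $\pi$, compare elements first by their images, and break ties by any fixed order of $F(a,b)$.
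\end{proof}

McNaughton's theorem describes the free mv-algebras by functions whose equality can be tested. We finish by showing that their non commutative counterparts have no such description.

\begin{corollary}
The equational theory of totally ordered pseudo mv-algebras is undecidable, already in three variables.
\end{corollary}
\begin{proof}
Take variables $a, b, m$. For each word $v$ in $a^{\pm 1}, b^{\pm 1}$ define a term $m_v$. For the empty word it is $m$, and for $x \in \{a,b\}$,
$$
m_{vx} = m_v \oplus x, \qquad m_{vx^{-1}} = m_v \ominus x .
$$
Consider the inequalities $m < m_v$ for $v \in T(w)$, and $1 < m_v < u$ for the prefixes $v$ of the words in $T(w)$. If they hold in an interval $[1,u]$ as in \ref{ncfacts} (\ref{dvu}), no truncation occurs, so $m_v = mv$ and $T(w)$ is positive. Hence $w \neq 1$ in $G$. If $w > 1$ in $G$, they hold in the lexicographic product $\Z \times \Gamma'$, where $m$ is the positive generator of the factor $\Z$ and $u = m^2$.

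In a chain, finitely many inequalities $x_j < y_j$ hold together if and only if $\bigwedge_j (y_j \ominus x_j)$ is not the least element. So the absence of a solution is expressed by an equation, and we conclude as in theorem \ref{undecidable}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix. Integer points of open polyhedra} \label{appendix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The first statement below is a qualitative form of Khinchine's flatness theorem (see \cite{Lo}). The second is the slicing argument of integer programming in fixed dimension (see \cite{KP}), carried out with parameters. An \emph{open polyhedron} is a subset of $\R^d$ defined by finitely many strict affine inequalities with real coefficients.

\begin{proposition} \label{flat}
Let $\Pi \subset \R^d$, $d \geq 1$, be an open polyhedron without integer points. Then some non zero linear form with integer coefficients is bounded on $\Pi$.
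\end{proposition}
\begin{proof}
We can assume that $\Pi$ is not empty. Let $C$ be the cone on which the linear parts of its inequalities are non negative. Then $\Pi + C \subset \Pi$, and the closure of $\Pi$ is the sum of a polytope and $C$.

Let $T$ be the closure of the image of $C$ in the torus $\R^d/\Z^d$. It is a closed submonoid of a compact group, hence a subgroup. If $T$ were the whole torus, the image of $C$ would meet the image of the open set $-\Pi$, and $\Pi + C$ would contain an integer point. So $T$ is a proper closed subgroup, and a non trivial character is trivial on it. That is, some non zero integer linear form takes integer values on $C$. Since $C$ is a cone, the form vanishes on $C$. Therefore it is bounded on $\Pi$.
\end{proof}

A \emph{family of open polyhedra} is given by finitely many rational polynomials $\ell_i(\theta, z)$ which are affine in $z$. Its members are the sets
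$$
\Pi(\theta) = \{z \in \R^d \;|\; \ell_i(\theta, z) > 0 \;\text{ for all } i\}, \qquad \theta \in \R^r .
$$

\begin{proposition} \label{latticefree}
Given a family of open polyhedra, one can enumerate real formulas $\varphi_1, \varphi_2, \ldots$ such that, for every $\theta \in \R^r$, the set $\Pi(\theta)$ has no integer point if and only if $\theta$ satisfies some $\varphi_n$.
\end{proposition}
\begin{proof}
We use induction on $d$. For $d = 0$ take the formula which says that $\Pi(\theta)$ is empty.

Let $d \geq 1$. For $U \in GL_d(\Z)$ and $j \in \Z$, the slices
$$
\Pi_{U,j}(\theta) = \{z' \in \R^{d-1} \;|\; U^{-1}(j, z') \in \Pi(\theta)\}
$$
form a family of open polyhedra, to which the induction applies. For each $U$ and each $N \in \N$, take the real formula which says that the first coordinate of $Uz$ lies in $[-N, N]$ for all $z \in \Pi(\theta)$. Form its conjunction with one formula from the sequence of each slice $\Pi_{U,j}$, $|j| \leq N$. Enumerate all the formulas so obtained.

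If $\theta$ satisfies one of them, an integer point of $\Pi(\theta)$ would give an integer point of one of those slices, so there is none. Conversely, suppose that $\Pi(\theta)$ has no integer point. Then no slice has one. Divide the linear form of proposition \ref{flat} by the greatest common divisor of its coefficients, and take it as the first row of a matrix $U \in GL_d(\Z)$. For $N$ large, $\theta$ satisfies one of the formulas attached to $U$ and $N$.
\end{proof}

\end{document}
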